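\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}\newcommand{\cZ}{\mathcal Z}\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}\newcommand{\cL}{\mathcal L}\newcommand{\cA}{\mathcal A}
\newcommand{\bT}{\mathbb T}\newcommand{\bX}{\mathbb X}\newcommand{\bU}{\mathbb U}
\newcommand{\bK}{\mathbb K}\newcommand{\bA}{\mathbb A}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}\newcommand{\fn}{\mathfrak n}
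\newcommand{\sL}{\mathsf L}\newcommand{\sV}{\mathsf V}\newcommand{\sM}{\mathsf M}
\newcommand{\sa}{\mathsf a}\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\re}{Re}

\title{Pressure and energy of dilute spin-polarized hydrogen:\\ From electrons and nuclei to the quantum gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider spin-polarized electrons and nuclei of unit charge with Coulomb interactions in the thermodynamic limit, assuming that the atoms they form stay strictly below the threshold for binding to each other. We show that at low density $\rho$ and temperatures of order $\rho^{2/3}$ the pressure and the momentum distribution of the atoms are those of an ideal quantum gas: a Bose gas if the nuclei are fermions, and a Fermi gas if they are bosons. In the first case we also prove the Dyson--Lieb--Yngvason formula for the ground state energy, with the scattering length defined by the four-body Coulomb problem. The assumption is necessary up to a borderline case. We verify it when a sufficiently strong bounded repulsion of finite range acts between the nuclei. For purely Coulombic hydrogen it is supported by numerical work, but remains unproved.
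\end{abstract}

\section{Introduction}
The mathematical theory of dilute quantum gases starts from point particles with a prescribed statistics and a short-range interaction. For bosons the ground state energy is known to leading order \cite{Dy,LY} and beyond \cite{FS,BBCOS}, and the free energy is known at temperatures of order $\rho^{2/3}$ \cite{Se08,Yi}. Weakly attractive tails are allowed in \cite{Lee,Yi2}. For fermions there are corresponding results with spin \cite{LSS,Se06,GHNS}, and the pressure of the spin-polarized gas was determined by Lauritsen and Seiringer \cite{LS1,LS2}.

The particles of these models stand for atoms. Ehrenfest and Oppenheimer \cite{EO} argued that a stable cluster is a boson or a fermion according to the parity of the number of fermions in it. To justify the models one has to derive this rule, and the resulting equation of state, from the Coulomb Hamiltonian of electrons and nuclei at positive density.

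The closest results are those on the atomic and molecular limit by Fefferman \cite{Fe}, Conlon--Lieb--Yau \cite{CLY}, Macris--Martin \cite{MM} and Graf--Schenker \cite{GS}, see the reviews \cite{BM,Leb}. Under an assumption on the ground state energies of finite clusters they show that Coulomb matter behaves as a \emph{classical} ideal gas of atoms. The density there is exponentially small in the inverse temperature $\beta$, so neither the statistics of the atoms nor their interaction is visible. Degeneracy sets in only at $\rho\sim\beta^{-3/2}$. The condensation of tightly bound pairs has been derived within the BCS functional \cite{HS}.

In this paper we treat the degenerate regime and the ground state. We do so for spin-polarized hydrogen, which is expected to remain a gas at zero temperature \cite{SN,VBC} and has been Bose condensed \cite{Fr}. Assuming that the atoms do not bind, we obtain the ideal Bose or Fermi gas at $\rho\sim\beta^{-3/2}$. For bosonic atoms we further show that the ground state energy density is
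\[
e(\rho)=-E\rho+4\pi\kappa a\rho^2(1+o(1))\qquad\text{as }\rho\to0 .
\]
Here $-E$ is the energy of an atom, $1/(2\kappa)$ its mass and $a$ the atom--atom scattering length. The nuclei have finite mass, and no Born--Oppenheimer approximation is made.

\subsection{Precise statement}
Let $M\ge2$ be the mass ratio. For $N$ electrons at $x_i\in\R^3$ and $N$ nuclei at $y_k\in\R^3$ define
\[
H_N=\sum_{i=1}^N\Big(-\Delta_{x_i}-\frac1M\Delta_{y_i}\Big)-\sum_{i,k}\frac1{|x_i-y_k|}+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\Big(\frac1{|y_k-y_l|}+U(y_k-y_l)\Big).
\]
Here $U$ is real, even, bounded and of compact support. Hydrogen corresponds to $U=0$. There are no spin variables. The Hilbert space $\mathcal H_N$ consists of functions antisymmetric in the electrons. We put $\varsigma=+1$ if they are antisymmetric in the nuclei and $\varsigma=-1$ if they are symmetric in the nuclei.

For one electron and one nucleus let $\kappa=1/(M+1)$, $X=\kappa(x+My)$ and $r=x-y$. Then $H_1=-\kappa\Delta_X+\mathfrak h$, where $\mathfrak h=-(1+M^{-1})\Delta_r-|r|^{-1}$. The operator $\mathfrak h$ has the normalized ground state $\phi>0$ with energy $-E=-M/(4M+4)$, and its next eigenvalue is $-E/4$. On $\bigoplus_N\mathcal H_N$ we write $\cN=\bigoplus N$ and
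\[
K=\bigoplus_N K_N,\qquad K_N=H_N+EN,\qquad \cP_R=\#\{k<l:|y_k-y_l|\le R\}.
\]

\begin{defn}\label{d.nb}
The system is \emph{strictly non-binding} if for every $R>0$ there is a $\delta>0$ with $K\ge\delta\cP_R$.
\end{defn}

In words, no group of atoms binds, even if a weak short-range attraction between the nuclei is added.

\begin{prop}\label{p.nb}
There are $R_*,t_*>0$, depending only on $M$, such that the system is strictly non-binding whenever $U\ge t_*\one_{\{|x|\le R_*\}}$. For $U=t\one_{\{|x|\le R_*\}}$ there is a $t_c\in\R$ such that the system is strictly non-binding for all $t>t_c$, while $K\not\ge0$ for all $t<t_c$.
\end{prop}

We confine the particles to $\Lambda=[0,L]^3$ with Dirichlet boundary conditions. The pressure $\psi(\beta,z)$, the free energy $\ff(\beta,\rho)$ and the ground state energy $e(\rho)$ are the limits as $L\to\infty$ (and $N/L^3\to\rho$) of
\[
\frac1{\beta L^3}\log\Tr z^{\cN}e^{-\beta K},\qquad -\frac1{\beta L^3}\log\Tr e^{-\beta H_N},\qquad \frac1{L^3}\inf\operatorname{spec}H_N .
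\]
For the existence of such limits see \cite{LL}. We do not need it, as our statements hold for all limit points.

We call the fugacity $z$ \emph{admissible} if $0<z<1$ for $\varsigma=+1$, and if $z>0$ for $\varsigma=-1$. The ideal gas at $\beta=1$ has
\[
\psi_0(z)=\varsigma(4\pi\kappa)^{-3/2}\Li_{5/2}(\varsigma z),\qquad \ff_0(\varrho)=\sup_{z\text{ admissible}}[\varrho\log z-\psi_0(z)].
\]
Its critical density is $\varrho_c=(4\pi\kappa)^{-3/2}\Li_{3/2}(1)$ for $\varsigma=+1$ and $\varrho_c=\infty$ for $\varsigma=-1$. Let $z_\varrho$ be its fugacity at density $\varrho$, with $z_\varrho=1$ for $\varrho\ge\varrho_c$.

The \emph{momentum distribution of the atoms} in a normalized $\Psi\in\mathcal H_N$ is
\[
m(k)=\frac{N^2}{L^3}\Big\|\iint e^{-ik\cdot X}\phi(r)\Psi\,dx_1dy_1\Big\|^2,
\]
where $X,r$ refer to $x_1,y_1$. For mixed states it is defined by averaging.

\begin{thm}[Positive temperature]\label{t.T}
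Let the system be strictly non-binding. Fix an admissible $z$ and $\varrho>0$, and put $\rho=\varrho\beta^{-3/2}$. Then, as $\beta\to\infty$,
\begin{equation}\label{e.main}
\beta^{5/2}\psi(\beta,z)\to\psi_0(z),\qquad \beta^{5/2}\big(\ff(\beta,\rho)+E\rho\big)\to\ff_0(\varrho).
\end{equation}
Moreover, in the canonical Gibbs state and for every bounded continuous $G$,
\begin{equation}\label{e.mom}
\beta^{3/2}\int G(\beta^{1/2}k)\,m(k)\frac{dk}{(2\pi)^3}\to\int\frac{G(k)}{z_\varrho^{-1}e^{\kappa|k|^2}-\varsigma}\frac{dk}{(2\pi)^3}+[\varrho-\varrho_c]_+G(0)
\end{equation}
as first $L\to\infty$ and then $\beta\to\infty$.
\end{thm}

The last term is Bose--Einstein condensation of the atoms in the generalized sense, at Einstein's critical density.

To state the second theorem we need the scattering length. We regard translation invariant functions of two electrons and two nuclei as functions of $q=(u,r,r')\in\R^9$. Here $(X,r)$ and $(X',r')$ are the coordinates of $(x_1,y_1)$ and $(x_2,y_2)$, and $u=X-X'$. Let $W_0(q)$ be the interaction between these two pairs, and let $\cA$ be the identity minus the exchange of $x_1$ and $x_2$. Write $\phi\phi=\phi(r)\phi(r')$ and
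\[
\Phi_0=\cA(\phi\phi),\qquad S_0=W_0\,\phi\phi,\qquad \cL(\Phi)=\int\Big(\iint S_0\Phi\,dr\,dr'\Big)du .
\]
As the pairs are neutral, $\|S_0\one_{|u|>\tau}\|_2\le C(1+\tau)^{-3/2}$. By Newton's theorem $\iint S_0\,\phi\phi\,dr\,dr'$ decays exponentially in $u$, so $\cL(\Phi_0)$ is finite.

\begin{defn}\label{d.a}
For $\varsigma=+1$ the \emph{atom--atom scattering length} $a$ is given by
\[
8\pi\kappa a=\inf_\omega\Big[\cL(\Phi_0)-2\cL(\omega)+\tfrac12\ex{\omega,K_2\omega}\Big],
\]
with $\omega\in C_c^\infty(\R^9)$ real and antisymmetric in the electrons and in the nuclei.
\end{defn}

The bracket is formally $\frac12\ex{\Phi_0-\omega,K_2(\Phi_0-\omega)}$, so this is the usual variational definition.

\begin{thm}[Zero temperature]\label{t.0}
Let the system be strictly non-binding. If $\varsigma=+1$, then $0<a<\infty$ and
\[
e(\rho)=-E\rho+4\pi\kappa a\rho^2(1+o(1))\qquad\text{as }\rho\to0 .
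\]
If $\varsigma=-1$, then $e(\rho)=-E\rho+\frac35(6\pi^2)^{2/3}\kappa\rho^{5/3}(1+o(1))$.
\end{thm}

\begin{remark}
Some assumption is needed. If $K\not\ge0$, place rotation averaged bound clusters in disjoint balls. This gives $e(\rho)\le-(E+c)\rho$ for small $\rho$, and both theorems fail. For the family in Proposition~\ref{p.nb} they thus hold for all $t>t_c$ and fail for all $t<t_c$.

We do not prove that $U=0$ is strictly non-binding. That would require the sharp constant in the stability of matter, and it depends on $M$. Monte Carlo computations indicate that spin-polarized hydrogen is a gas \cite{VBC} and that spin-polarized tritium is a liquid \cite{BVB}.
\end{remark}

\begin{remark}
Our proofs give no rates of convergence. It also remains open to derive the interaction corrections at positive temperature \cite{Se08,Yi,LS1,LS2} from the Coulomb Hamiltonian.
\end{remark}

\subsection{Strategy of proof}
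The works \cite{Fe,CLY,GS} localize to cells that typically contain at most one cluster. Decoupling the Coulomb interaction of such cells costs at least of order $\rho^{1/3}$ per particle. This is much more than the energies $\rho^{2/3}$ and $\rho$ we have to resolve, so we do not localize.

Instead we first show that $K$ controls the centre-of-mass kinetic energy of the atoms and the number of particles outside isolated ground state atoms. We then remove one atom from an equilibrium state, and use that this cannot lower the free energy. The outcome is a sharp bound on the density or the entropy, which we integrate.

Write $\sV=L^3\beta^{-3/2}$. At positive temperature $o(1)$ refers to the limit $L\to\infty$ followed by $\beta\to\infty$. We prove the following for strictly non-binding systems.

\begin{prop}\label{p.T}
Let $z<z'$ be admissible. Then $\beta^{5/2}\psi(\beta,z)\le C\psi_0(z')+o(1)$, with $C$ independent of $z,z'$. The grand canonical Gibbs state $\Gamma$ and its entropy $S(\Gamma)$ satisfy
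\[
\frac{\ex{\cN}}{\sV}\le z\psi_0'(z)+o(1)\quad(\varsigma=-1),\qquad
\frac{S(\Gamma)}{\sV}\le\frac52\psi_0(z)-z\psi_0'(z)\log z+o(1)\quad(\varsigma=+1).
\]
\end{prop}

\begin{prop}\label{p.0}
Let $\varsigma=+1$. Then $a>0$, and the particle number $N$ of any ground state of $K-\mu\cN$ satisfies $\limsup_{\mu\downarrow0}\limsup_{L\to\infty}N/(\mu L^3)\le1/(8\pi\kappa a)$.
\end{prop}

\begin{prop}\label{p.trial}
The formulas for $\ff$ and $e$ in Theorems~\ref{t.T} and~\ref{t.0} hold as upper bounds.
\end{prop}

\begin{proof}[Proof of \eqref{e.main} and of Theorem~\ref{t.0}]
The right sides in Proposition~\ref{p.T} are the density and the entropy of the ideal gas. For $\varsigma=-1$ integrate the density in $\log z$, starting at a small fugacity. For $\varsigma=+1$ integrate the entropy in the temperature at fixed chemical potential, starting at a small multiple of $1/\beta$. The integrands are monotone, so Riemann sums suffice. The initial values are small by the first bound of Proposition~\ref{p.T}. Hence $\limsup\beta^{5/2}\psi\le\psi_0(z)$.

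Now $z^N\Tr e^{-\beta K_N}\le\Tr z^{\cN}e^{-\beta K}$. This gives the lower bound on $\ff$ and, with Proposition~\ref{p.trial}, the lower bound on $\psi$.

For $\varsigma=-1$ the lower bound on $e$ follows from $e\ge\ff$ by letting $\varrho\to\infty$. For $\varsigma=+1$ we integrate Proposition~\ref{p.0} from $\mu=0$, where the ground state energy vanishes. This gives $e(\rho)+E\rho\ge\mu\rho-(1+o(1))\mu^2/(16\pi\kappa a)$. Choose $\mu=8\pi\kappa a\rho$.
\end{proof}

\paragraph*{Structure of the paper:}
In Section~\ref{s.pre} we map the system into a Fock space of atoms. In Section~\ref{s.coul} we bound the Coulomb energy and prove Proposition~\ref{p.nb}. Section~\ref{s.rem} concerns the removal of atoms. Proposition~\ref{p.T} and \eqref{e.mom} are proved in Section~\ref{s.T}, Proposition~\ref{p.0} in Section~\ref{s.0}, and Proposition~\ref{p.trial} in Section~\ref{s.trial}. Appendix~\ref{s.app} contains a lemma on the four-body problem.

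\section{Preliminaries}\label{s.pre}
\begin{notation}\hfill
\begin{itemize}
\item $\eta$ is smooth and non-increasing, with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$.
\item A particle of either kind is denoted by its position $p$. The charge of a configuration is $\nu=\sum\delta_{y_k}-\sum\delta_{x_i}$.
\item A \emph{pair} $\alpha=(i,k)$ consists of an electron and a nucleus. Its coordinates are $\xi_\alpha=(X_\alpha,r_\alpha)$, and $D_\alpha$ is the distance from $X_\alpha$ to the nearest particle not in $\alpha$.
\item For $\Psi\in\mathcal H_N$ we put $\Psi^{(1)}(\xi;Y)=N\Psi$ and $\Psi^{(2)}(\xi,\xi';Y)=N(N-1)\Psi$. Here $\xi,\xi'$ are the pairs $(1,1),(2,2)$, and $Y$ stands for the remaining particles.
\item $K^0$ is $K$ with $U=0$. Constants $C,c>0$ may depend on $M$ and $U$.
\end{itemize}
\end{notation}

\subsection{Atoms}
Let $R$ be large and $2R\le\ell\le\infty$. For a pair $\alpha$ and a set of pairs $\sM$ define
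\[
\theta_\alpha=\frac\pi2\,\eta\Big(\frac{20|r_\alpha|}{\min\{D_\alpha,\ell\}}\Big)\Big(1-\eta\Big(\frac{D_\alpha}R\Big)\Big),\qquad
\Theta_\sM=\prod_{\alpha\in\sM}\sin\theta_\alpha\prod_{\alpha\notin\sM}\cos\theta_\alpha .
\]
Then $\sum_\sM\Theta_\sM^2=1$ and $\sum_\sM|\nabla\Theta_\sM|^2=\sum_\alpha|\nabla\theta_\alpha|^2$. If $\theta_\alpha>0$, then $D_\alpha>R$ and $|r_\alpha|<\min\{D_\alpha,\ell\}/10$. Two such pairs cannot share a particle, since each would be more than nine times as long as the other.

On the support of $\Theta_\sM$ we call the pairs in $\sM$ \emph{atoms} and the other particles \emph{unmatched}. Let $d_\alpha$ be the distance from $X_\alpha$ to the other atomic centres and the unmatched particles. Two atoms satisfy $|r_\alpha|,|r_\beta|\le|X_\alpha-X_\beta|/9$, and therefore
\begin{equation}\label{e.d}
\tfrac89d_\alpha\le D_\alpha\le\tfrac{10}9d_\alpha,\qquad d_\alpha\ge\tfrac9{10}R,\qquad|r_\alpha|\le\tfrac19d_\alpha .
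\end{equation}

For $0\le m\le N$ define
\[
(\cJ\Psi)_m(\xi_1,\dots,\xi_m;Y)=\frac{N!}{(N-m)!\sqrt{m!}}\,\Theta_{\{(1,1),\dots,(m,m)\}}\Psi .
\]
Exchanging two atoms multiplies this by $\varsigma$. Thus $\cJ$ is an isometry into the tensor product of a Fock space of atoms, with statistics $\varsigma$, and the Fock spaces of unmatched electrons and nuclei. It commutes with multiplication by symmetric functions of the positions. (Enlarged Fock spaces for composite particles go back to \cite{Gi}.) We write $\hat\Psi=\cJ\Psi$.

Let $\phi_\ell$ be the normalization of $\phi(r)\eta(40|r|/\ell)$. Then $\|\phi_\ell-\phi\|+\|(\mathfrak h+E)\phi_\ell\|\le Ce^{-c\ell}$. On the enlarged space we set
\[
\bT=\sum_\alpha-\kappa\Delta_{X_\alpha},\qquad\bX=\sum_\alpha(1-|\phi_\ell\rangle\langle\phi_\ell|)_\alpha,\qquad\bK=\bT+\bX+\bU .
\]
Here $\bU$ is the sum, over the cubes of the unit lattice, of the squared number of unmatched particles in the cube. Expectations of these operators are always taken in $\hat\Psi$.

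Let now $\ell<\infty$. A pair is \emph{tight} if $|r_\alpha|\le\ell/20$, and \emph{clean} if in addition $D_\alpha\ge2\ell$. Let $\cZ$ be the number of tight pairs with $D_\alpha\le4\ell$. Denote by $\fa_\xi$ the annihilator of an atom, and put
\[
\fb_X=\int\phi_\ell(r)\fa_{(X,r)}\,dr,\qquad b_X\Psi=\int\phi_\ell(r)\Psi^{(1)}(X,r;\cdot)\,dr .
\]
We write $\fb(f)=\int f(X)\fb_X\,dX$ for real $f$, and likewise $b(f)$. A clean pair has $\theta=\pi/2$ and does not affect the angles of pairs disjoint from it. Hence
\begin{equation}\label{e.clean}
\fa_\xi\hat\Psi=\cJ\Psi^{(1)}(\xi;\cdot)\quad\text{on configurations in which $\xi$ is clean.}
\end{equation}
On any other set of configurations the left side has at most the norm of the right side. So
\begin{equation}\label{e.transfer}
\int\|\cJ b_X\Psi-\fb_X\hat\Psi\|^2dX\le4\ex{\Psi,\cZ\Psi}.
\end{equation}
This remains true if $X$, and the centres counted in $\cZ$, are restricted to a given set.

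\subsection{Useful bounds}
We use the following version of Dyson's lemma \cite{Dy,LY}. Let $\Omega$ be convex and let $d(X)$ be the distance to a finite subset of $\Omega$. If $\varphi\in H^1(\Omega)$ vanishes where $d\le R/2$, then for $w\ge0$
\begin{equation}\label{e.hardy}
\int_\Omega w(d)|\varphi|^2\le\frac2R\int_{R/2}^\infty w(t)t^2dt\int_\Omega|\nabla\varphi|^2 .
\end{equation}
Indeed, along each ray of a Voronoi cell $|\varphi(t)|^2\le\frac2R\int|\varphi'(s)|^2s^2ds$. By \eqref{e.d} this applies to $\hat\Psi$ as a function of each $X_\alpha$.

For $\tau\ge\ell$ let $\cD_\tau$ be the number of $(p,p')$ with $|p-p'|\le\tau$, $p=p'$ allowed, such that $p$ does not belong to a tight pair with $D_\alpha\ge\tau$. Note that $\cZ\le\cD_{5\ell}$.

\begin{lemma}\label{l.count}
We have $\cP_\tau\le C\tau^6\cJ^*\bK\cJ$ for $\tau\ge1$. For $\tau\ge\ell$,
\[
\cD_\tau\le C\tau^6\cJ^*\bK\cJ,\qquad\sum_QN_Q^2\le C\cN+C\tau^3\cJ^*\bK\cJ,
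\]
where $Q$ runs over a tiling by cubes of side $\tau$ and $N_Q$ is the number of particles in $Q$.
\end{lemma}
\begin{proof}
Mark the unmatched particles and those in atoms with $d_\alpha\le2\tau$ or $|r_\alpha|>\ell/20$. Both $\cP_\tau$ and $\cD_\tau$ count only couples of marked particles. A unit cube contains at most two particles belonging to atoms. So both are at most $C\tau^3$ times the sum of $\bU$ and the number of marked atoms. By \eqref{e.hardy} that number is at most $C\tau^3\bT+\bX$.

Suppose $Q$ contains $n\ge2$ atomic centres. Then half of them have another centre in $Q$ within $C\tau n^{-1/3}$. By \eqref{e.hardy} with $\Omega=Q$, the kinetic energy in $Q$ is at least $cn^2\tau^{-3}$. The squared numbers of unmatched particles in the cubes $Q$ sum to at most $C\tau^3\bU$. This proves the last bound.
\end{proof}

\section{The Coulomb energy}\label{s.coul}
We decompose the Coulomb potential into scales as in \cite{FL}. Let $g\ge0$ be smooth, radial and supported in $B(0,1/2)$, and put $g_s=s^{-3/2}g(\cdot/s)$. With a suitable normalization,
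\[
\frac1{|x|}=\int_0^\infty g_s*g_s(x)\frac{ds}{s^2}=V^<_\tau(x)+V^>_\tau(x),
\]
where the two terms come from $s<\tau$ and $s>\tau$. The potential $V_\tau^<\ge0$ has range $\tau$. The energy of $n$ particles interacting through $V^>_\tau$ is $\cF_\tau-Cn/\tau$, where $\cF_\tau=\frac12\int_\tau^\infty\|g_s*\nu\|^2s^{-2}ds$.

\begin{prop}\label{p.coer}
There is an $R_0$ such that for $R\ge R_0$ and $2R\le\ell\le\infty$
\begin{align}
K^0+C\cP_{10R}+Ce^{-c\ell}\cN&\ge\cJ^*\big[(1-CR^{-2})\bT+c\bX+cR^{-1}\bU\big]\cJ,\label{e.A}\\
K^0+C\cP_{10R}+CR^{-1}\cN&\ge\cF_{R/4}.\label{e.B}
\end{align}
\end{prop}

This does not use Definition~\ref{d.nb}. For the proof fix $\sM$. Let $n$ be the number of unmatched electrons, which is also the number of unmatched nuclei. Let $\nu_u$ be their charge and $\mathcal V_u$ their interaction energy through $V^<_{R/4}$.

\subsection{Unmatched particles}
\begin{lemma}\label{l.unm}
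For large $R$, on functions of the form $\Theta_\sM\Psi$,
\[
\sum_{i\text{ unmatched}}-\Delta_{x_i}+\mathcal V_u+En\ge\frac n{100}-C\cP_{10R}.
\]
\end{lemma}
\begin{proof}
We begin with an inequality of Baxter's type \cite{Ba}. For any set of electrons and nuclei,
\begin{equation}\label{e.bax}
\text{energy through }V_\tau^<\ \ge\ -C\sum_i\delta(x_i)^{-1}\one_{\delta(x_i)\le\tau},
\end{equation}
where $\delta$ is the distance to the nuclei. To see this fix $s$ and $Z\in\R^3$. Let $G_p=g_s(Z-p)/\|g_s\|_\infty$, and let $G_+$ and $G_-$ be the sums of $G_p$ over the nuclei and the electrons. The sum of $\pm G_pG_{p'}$ over $p\ne p'$, with the signs of the charge products, is bounded below by each of
\[
-2G_+G_-,\qquad G_+^2-G_+-2G_+G_-,\qquad(G_+-G_-)^2-G_+-G_-\ge-\tfrac14-2G_- .
\]
Use the first if $G_+\le2$, the second if $G_+>2$ and $G_-\le\frac12$, and the third otherwise. The sum is thus at least $-4G_-\one_{G_+>0}$. Integration in $Z$ and $s$ gives \eqref{e.bax}.

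Now fix the atoms and the nuclei. Call an unmatched nucleus \emph{lone} if no other nucleus lies within $10R$, and \emph{crowded} otherwise. At most $2\cP_{10R}$ are crowded. Apply \eqref{e.bax} to the unmatched electrons and the crowded nuclei. What remains is a one-body operator for the electrons. At a cost $CR^{-2}n$ we localize it to the balls of radius $2R$ around the lone nuclei, the $2R$-neighbourhood of the crowded ones, and the rest.

Near the crowded nuclei, the Lieb--Thirring inequality $\Tr(-\Delta-V)_-\le C\int V_+^{5/2}$ \cite{LT} bounds $\Tr(-\Delta-C/\delta+\frac1{16})_-$ by $C\cP_{10R}$. Near a lone nucleus we use
\[
-\Delta-|x-y_k|^{-1}\ge-\tfrac1{16}-\tfrac3{16}\Pi_k,
\]
with $\Pi_k$ the ground state projection. At a cost $Ce^{-cR}n$ we restrict the ground states to the balls $B(y_k,R/20)$. By the Pauli principle their total occupation is then at most the number $n'$ of lone nuclei with an unmatched electron within $R/20$.

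Such a nucleus and electron form a pair $\alpha\notin\sM$. So $\theta_\alpha<\pi/2$, which forces $D_\alpha<2R$. The third particle is neither a nucleus nor the electron of an atom, because the nucleus is lone. It is thus a second unmatched electron within $3R$, and we get $n'\le n/2$. The lemma follows from $E-\frac1{16}-\frac3{32}\ge\frac1{96}$, which holds for $M\ge2$.
\end{proof}

\subsection{Interactions of atoms}
Let $\sigma_\alpha$ be the charge of the atom $\alpha$ minus its average over rotations about $X_\alpha$. We set $\sigma_\alpha=0$ if $|r_\alpha|>d_\alpha/9$. By Newton's theorem and \eqref{e.d}, the atom interacts with the other atoms and the unmatched particles exactly as $\sigma_\alpha$ does. Only scales $s>R/2$ contribute to this interaction. With $\sigma_\alpha^s=g_s*\sigma_\alpha$, the Coulomb energy on the support of $\Theta_\sM$ is therefore
\begin{equation}\label{e.split}
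-\sum_\alpha\frac1{|r_\alpha|}+\mathcal V_u-\frac{Cn}R+\frac12\int_{R/4}^{R/2}\|g_s*\nu_u\|^2\frac{ds}{s^2}+\mathcal I,
\end{equation}
where
\[
\mathcal I=\frac12\int_{R/2}^\infty\Big(\Big\|g_s*\nu_u+\sum_\alpha\sigma_\alpha^s\Big\|^2-\sum_\alpha\|\sigma_\alpha^s\|^2\Big)\frac{ds}{s^2}.
\]
Let $P_\alpha=|\phi\rangle\langle\phi|$ act on $r_\alpha$, and let $Q_\alpha=1-P_\alpha$. For functions $w\ge0$ we have
\begin{equation}\label{e.PQ}
w(r_\alpha)\le2\ex{\phi,w\phi}+2\|w\|_\infty Q_\alpha .
\end{equation}
Dropping the positive term in $\mathcal I$ would give an error $d_\alpha^{-3}$, which just fails to be integrable in \eqref{e.hardy}. We need the following improvement.

\begin{lemma}\label{l.vdw}
For fixed centres and unmatched particles, as operators in the variables $r_\alpha$,
\[
\mathcal I\ge-CR^{-1/2}\sum_\alpha Q_\alpha-C\sum_\alpha d_\alpha^{-4}.
\]
\end{lemma}
\begin{proof}
We have $\|\sigma_\alpha^s\|\le C|r_\alpha|/s$, and $P_\alpha\sigma_\alpha^sP_\alpha=0$ since $\phi$ is radial. If $d_\alpha\ge2s$, then $\sigma^s_\alpha$ overlaps with no other term and drops out. Otherwise it is supported in $B(X_\alpha,s)$. Put
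\[
G_s=\{\alpha:s^{3/4}\le d_\alpha<2s\},\qquad\nu^s=g_s*\nu_u+\sum_{d_\alpha<s^{3/4}}\sigma_\alpha^s .
\]
The integrand of $\mathcal I$ equals
\begin{equation}\label{e.four}
\frac12\|\nu^s\|^2-\frac12\sum_{d_\alpha<s^{3/4}}\|\sigma_\alpha^s\|^2+\sum_{\alpha\in G_s}\ex{\sigma^s_\alpha,\nu^s}+\frac12\sum_{\alpha\ne\beta\in G_s}\ex{\sigma_\alpha^s,\sigma_\beta^s}.
\end{equation}
The balls $B(X_\alpha,d_\alpha/2)$ are disjoint. Hence the atoms of $G_s$ with centres in any ball of radius $2s$ satisfy
\begin{equation}\label{e.pack}
\sum d_\alpha^3\le Cs^3,\qquad\sum d_\alpha^2\le Cs^{9/4},\qquad\sum d_\alpha\le Cs^{3/2}.
\end{equation}

The second term of \eqref{e.four} integrates to at least $-C\sum|r_\alpha|^2d_\alpha^{-4}\one_{|r_\alpha|\le d_\alpha}$. By \eqref{e.PQ} this has the claimed form.

In the third term $|\ex{\sigma_\alpha^s,\nu^s}|\le m_\alpha:=Cd_\alpha s^{-1}\|\nu^s\|_{L^2(B(X_\alpha,s))}$, and $\nu^s$ does not depend on $r_\alpha$. As the $P_\alpha$--$P_\alpha$ block vanishes, $\ex{\sigma_\alpha^s,\nu^s}\ge-tm_\alpha^2-t^{-1}Q_\alpha$ for all $t>0$. By \eqref{e.pack}, $\sum m_\alpha^2\le Cs^{1/4}\|\nu^s\|^2$. With $t=cs^{-1/4}$, the first and third terms together are at least $-Cs^{1/4}\sum Q_\alpha$. This integrates to $-CR^{-3/4}\sum Q_\alpha$.

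The last term integrates to $\sum_{\alpha\ne\beta}W_{\alpha\beta}$, where $W_{\alpha\beta}$ is a function of $r_\alpha,r_\beta$. By \eqref{e.pack},
\[
\sum_\beta\|W_{\alpha\beta}\|\le\eps:=CR^{-1/2},\qquad\|W_{\alpha\beta}P_\alpha P_\beta\|\le C|X_\alpha-X_\beta|^{-3}.
\]
We estimate it as in mean-field theory \cite{Pi}. On the range of $1-P_\alpha P_\beta$ we have $W_{\alpha\beta}\ge-\|W_{\alpha\beta}\|(Q_\alpha+Q_\beta)$. Moreover $W_{\alpha\beta}P_\alpha P_\beta=Q_\alpha Q_\beta W_{\alpha\beta}P_\alpha P_\beta$. For normalized $\varphi$, moving $Q_\beta$ across in the off-diagonal terms gives
\[
\Big\|\sum_\beta W_{\alpha\beta}P_\alpha P_\beta\varphi\Big\|^2\le\sum_\beta\|W_{\alpha\beta}P_\alpha P_\beta\|^2+\Big(\sum_\beta\|W_{\alpha\beta}\|\,\|Q_\beta\varphi\|\Big)^2 .
\]
By Cauchy--Schwarz and Schur's test,
\[
\sum_{\alpha\ne\beta}W_{\alpha\beta}\ge-4\eps\sum Q_\alpha-C\eps^{-1}\sum_{\alpha\ne\beta}|X_\alpha-X_\beta|^{-6}.
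\]
By symmetry we may restrict the last sum to $d_\beta\ge d_\alpha$. These centres are $d_\alpha$-separated, so the sum is at most $C\sum d_\alpha^{-6}\le CR^{-2}\sum d_\alpha^{-4}$.
\end{proof}

\subsection{Proof of Propositions~\ref{p.coer} and~\ref{p.nb}}
We apply the IMS formula with the partition $\Theta_\sM$. We have $|\nabla\theta_\alpha|\le C/\min\{D_\alpha,\ell\}$ where $0<\theta_\alpha<\pi/2$. The pairs not in $\sM$ thus contribute at most $CR^{-2}n$ to the localization error. An atom contributes only in two cases.
\begin{itemize}
\item If $D_\alpha<2R$, then its nucleus has another nucleus within $3R$, or there is an unmatched electron within $2R$. These atoms contribute at most $CR^{-2}(n+\cP_{3R})$.
\item If $|r_\alpha|>\min\{D_\alpha,\ell\}/20$, then \eqref{e.d} and \eqref{e.PQ} bound its contribution by $C(R^{-2}Q_\alpha+d_\alpha^{-4}+e^{-c\ell})$.
\end{itemize}

Now insert \eqref{e.split} and use Lemmas~\ref{l.unm} and~\ref{l.vdw}. The terms with $Q_\alpha$ are absorbed by $\mathfrak h_\alpha+E\ge\frac34EQ_\alpha$, and $\sum Q_\alpha\ge\bX-Ce^{-c\ell}\cN$. By \eqref{e.hardy}, $\sum d_\alpha^{-4}\le CR^{-2}\bT$. Finally, for $R/4\le s\le R/2$ we have $\bU\le C\|g_s*\nu_u\|^2+C(n+\cP_R)$, as one sees by separating the nuclei in $\nu_u$ with the triangle inequality. This proves \eqref{e.A}.

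For \eqref{e.B} split the full Coulomb energy at the scale $R/4$. The short-range part is $-\sum V^<_{R/4}(r_\alpha)+\mathcal V_u$. Use $V^<_{R/4}(r)\le1/|r|$, $\mathfrak h\ge-E$ and Lemma~\ref{l.unm}.

For Proposition~\ref{p.nb} take $R=R_0$, $R_*=10R_0$ and $\ell=\infty$. If $t_*$ is the constant in front of $\cP_{10R}$ in \eqref{e.A}, then $K\ge c\cJ^*\bK\cJ$, and Lemma~\ref{l.count} applies. Let $t_c$ be the smallest $t$ with $K\ge0$. It is finite, since two atoms bind for very negative $t$. As $K$ is affine and increasing in $t$, the claim for $t>t_c$ follows. \qed

\medskip
From now on the system is strictly non-binding. Then $K^0\le CK$. Combining Proposition~\ref{p.coer} and Lemma~\ref{l.count}, and using the stability of matter \cite{LT} for the total kinetic energy, we get
\begin{equation}\label{e.apriori}
\cJ^*\bK\cJ\le C_R(K+e^{-c\ell}\cN),\qquad\cF_\tau\le C\tau^6K+\frac C\tau\cN,\qquad\text{kinetic energy}\le C(K+\cN)
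\end{equation}
for $R,\tau\ge R_0$. We take $R=R_0$ except in Section~\ref{s.mom}.

\section{Removal of atoms}\label{s.rem}
Let $m\in\{1,2\}$ and let $G\in H^2$ be a real function of $m$ pairs, compactly supported inside the box. Put $\sa(G)\Psi=\int G\Psi^{(m)}$, and let $W$ be the interaction between these $2m$ particles and the others. If $K\Psi=\mathcal E\Psi$, then testing with $G\otimes\Xi$ gives, in the sense of forms,
\begin{equation}\label{e.R1}
\ex{\Xi,(K-\mathcal E)\sa(G)\Psi}=-\ex{\Xi,\sa(K_mG)\Psi}-\ex{WG\otimes\Xi,\Psi^{(m)}}.
\end{equation}
Let $\chi$ be a bounded symmetric Lipschitz function of the remaining particles and $\Psi'=\sa(G)\Psi$. The IMS formula gives
\begin{equation}\label{e.R2}
\ex{\chi\Psi',(K-\mathcal E)\chi\Psi'}\le\||\nabla\chi|\Psi'\|^2-\re\ex{\chi^2\Psi',\sa(K_mG)\Psi}-\re\ex{WG\otimes\chi^2\Psi',\Psi^{(m)}}.
\end{equation}

Let $\ell$ be large, $\ell_1=\ell^8$ and $\sL\ge10\ell_1$. For $Z\in\R^3$ and $n_0\ge4$ we use the cut-off
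\[
\chi=\eta(n/n_0),\qquad n=\sum_p\min\{1,e^{3-|p-Z|/\sL}\}.
\]
It satisfies
\begin{equation}\label{e.chi}
|\nabla\chi|^2\le\frac C{n_0\sL^2},\qquad|\nabla_Z\chi|^2\le\frac C{\sL^2}\one_{n\ge n_0}.
\end{equation}
Removing an atom or a tight pair centred in $B(Z,2\sL)$ lowers $n$ by exactly $2$. In particular $n$ commutes with all number preserving operators on the atoms in this ball.

Let $\bX^Z$ and $\cZ^Z$ count only centres in $B(Z,2\sL)$, and let $\cD^Z$ be the part of $\cD_{4\ell_1}$ with $p\in B(Z,3\sL)$. Define
\[
\fe_\tau=\|\nabla V_\tau^>*\nu\|_{L^2(B(Z,3\sL))}+\tau^{-1/2}.
\]
Since $0\le\hat V^>_\tau\le4\pi/|k|^2$, we have $\|\nabla V^>_\tau*\nu\|_{L^2(\R^3)}^2\le8\pi\cF_\tau$. Removing a tight pair does not increase $n$ or $\cD^Z$, and it increases $\fe_\tau$ by at most a constant factor.

In the next two lemmas $f$ is real and supported in $B(Z,2\sL)$, and $F=f(X)\phi_\ell(r)$. Thus $\sa(F)=b(f)$.

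\begin{lemma}\label{l.weight}
Let $w,w'\ge0$ be symmetric functions with $w(Y)\le w'(\xi,Y)$ for all tight $\xi$. Then
\[
\|w\one_{n\le3n_0}b(f)\Psi\|^2\le Cn_0\|f\|^2\|w'\Psi\|^2 .
\]
The same holds with $\phi_\ell$ replaced by any normalized function supported in $|r|\le\ell/20$.
\end{lemma}
\begin{proof}
Expand $F$ in its singular value decomposition. Electron annihilators have norm one, so $\|b(f)\Psi\|^2$ is at most $\|f\|^2$ times the expected number of nuclei in $B(Z,3\sL)$. This is the case $w=w'=1$. In general $\one_{w>s}b(f)=\one_{w>s}b(f)\one_{w'>s}$, and we integrate against $2s\,ds$.
\end{proof}

\begin{lemma}\label{l.I}
Let $\cW(Y)=\int_{B(Z,2\sL)}dX\int\phi_\ell(r)^2W(\xi;Y)^2dr$. Then
\begin{equation}\label{e.W}
\cW\le C\fe_\tau^2+C\tau(n+\cD^Z)\qquad\text{for }\ell\le\tau\le\ell_1 .
\end{equation}
Restrict the integral $\ex{WF\otimes\Xi,\Psi^{(1)}}$ to a set of $(X,Y)$ that is symmetric in $Y$. It is then bounded by
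\begin{align}
C\|f\|_\infty\|\fe_\ell\Xi\|\ex{\bX^Z}^{1/2}&\qquad\text{if $\dist(X,Y)\ge2\ell$ on the set},\label{e.far}\\
\|f\|_\infty\|\cW^{1/2}\Xi\|\ex{\cZ^Z}^{1/2}&\qquad\text{if $\dist(X,Y)\le4\ell$ on the set}.\label{e.near}
\end{align}
\end{lemma}
\begin{proof}
The part of $W$ coming from $V^>_\tau$ is the integral of $\nabla V_\tau^>*\nu$ along the segment from $x$ to $y$. It contributes $C\fe_\tau^2$ to $\cW$. The rest comes from potentials of range $\tau$ with squared $L^2$-norm at most $C\tau$. The number of couples of particles within $2\tau$ of each other, the first in $B(Z,3\sL)$, is at most $2n+\cD^Z$. This gives \eqref{e.W}.

The bound \eqref{e.near} is Cauchy--Schwarz. If $\dist(X,Y)\ge2\ell$, then only $V^>_\ell$ contributes, and $W\phi_\ell$ is orthogonal to $\phi_\ell$ by Newton's theorem. So \eqref{e.far} follows from \eqref{e.clean} and Cauchy--Schwarz.
\end{proof}

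\section{Positive temperature}\label{s.T}
In this section $\ell=(\log\beta)^2$. Expectations and squared norms include the average over the eigenfunctions $\Psi$ of the Gibbs state $\Gamma$. Let $\Gamma^{\rm at}$ be the restriction of $\cJ\Gamma\cJ^*$ to the atoms in the internal state $\phi_\ell$, and let $\gamma$ be its one-particle density matrix on $L^2(\Lambda)$.

\subsection{A priori bounds}
By \eqref{e.apriori},
\begin{equation}\label{e.gamma}
0\le\ex{\cN}-\Tr\gamma\le\ex{\bK},\qquad\kappa\Tr(-\Delta)\gamma\le\ex{\bK}\le C\ex{K+e^{-c\ell}\cN}.
\end{equation}
We claim that
\begin{equation}\label{e.S}
S(\Gamma)\le S(\Gamma^{\rm at})+o(1)\big(\beta\ex K+\ex{\cN}+\sV\big).
\end{equation}
The isometry preserves the entropy. By subadditivity it suffices to bound the entropies of the excited atoms, the unmatched electrons and the unmatched nuclei. For either statistics, a state with one-particle density matrix $\gamma'$ has entropy at most $\Tr w\gamma'+2\Tr e^{-w}$ for any $w\ge1$. We choose $w=\beta^{-1}w_0+10\log\beta$, with $w_0=-\Delta$ on $\Lambda$ for unmatched particles and $w_0=-\Delta_X-\Delta_r+|r|^2$ for excited atoms. Then $\Tr e^{-w}\le C\beta^{-4}\sV$. By \eqref{e.apriori} and the IMS formula,
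\[
\Tr w\gamma'\le C\beta^{-1}\ex{K+\ell^2\cN}+C\ex{\bK}\log\beta .
\]
This proves \eqref{e.S}.

Let $\Gamma$ be grand canonical and $z'=ze^{2\sigma}$. By \eqref{e.gamma} and \eqref{e.S},
\begin{align*}
\log\Tr z^{\cN}e^{-\beta K}+\tfrac\beta2\ex K+\sigma\ex{\cN}
&\le S(\Gamma^{\rm at})-c\beta\Tr(-\Delta)\gamma+\log z'\Tr\gamma+o(\sV)\\
&\le(C\psi_0(z')+o(1))\sV .
\end{align*}
The last step is the variational principle for an ideal gas. This is the first claim of Proposition~\ref{p.T}. As the partition function is at least $1$, we also obtain
\begin{equation}\label{e.KN}
\beta\ex K+\ex{\cN}\le C\sV .
\end{equation}
In the rest of this section constants may depend on $z$ or $\varrho$.

\subsection{Occupation numbers}
By \cite{CM} there is a real $\varpi\in C_c^\infty((-\frac12,\frac32))$ such that the functions $\sqrt2\varpi(t-j)\cos(\pi(i+\frac12)(t-j))$, with $j\in\mathbb Z$ and $i\ge0$, form an orthonormal basis of $L^2(\R)$. Take tensor products and dilate by $\sL=J\beta^{1/2}$, with $J$ large. This gives a basis $f_{jk}$, with $j\in\mathbb Z^3$ and $k\in\frac\pi\sL(\mathbb N_0+\frac12)^3$.

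Each $f_{jk}$ is supported in a cube of side $2\sL$ with centre $Z_j$, and $\|f_{jk}\|_\infty\le C\sL^{-3/2}$. Call $k$ \emph{low} if $\beta^{1/2}|k|\le k_0$, and put $f'_{jk}=(-\Delta-|k|^2)f_{jk}$. Parseval's identity on these cubes gives
\begin{equation}\label{e.bessel}
\sum_{j,k}|k|^2|\ex{f_{jk},\varphi}|^2\le C\|\nabla\varphi\|^2+\frac C{\sL^2}\|\varphi\|^2,\qquad\sum_{j,\ k\text{ low}}|\ex{f_{jk}',\varphi}|^2\le\frac{Ck_0^2}{J^2\beta^2}\|\varphi\|^2 .
\end{equation}
Let $\fn_{jk}=\fb(f_{jk})^*\fb(f_{jk})$, and let $n_j$ be the function $n$ for $Z=Z_j$. Put $w_k=\beta\kappa|k|^2-\log z$ and $\bar n_k=(e^{w_k}-\varsigma)^{-1}$. We write $\sum'$ for the sum over low $k$ and those $j$ whose cube lies in $\Lambda$.

\begin{lemma}\label{l.occ}
For fixed $k_0,J,n_0$,
\[
\sum\nolimits'\big[\ex{\fn_{jk}\one_{n_j\le n_0}}-\bar n_k\big]_+\le\Big(\frac{Ck_0}J+\frac C{n_0}+o(1)\Big)\sV .
\]
\end{lemma}
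\begin{proof}
We use a form of the energy--entropy balance inequality \cite{FV}. Let $b=b(f_{jk})$ and $B=\chi b$, which is bounded by Lemma~\ref{l.weight}. Let $\mathcal E$ be the eigenvalue of $K$ on $\Psi$. The form of the Gibbs weights and $e^{-t}\ge1-t$ give
\begin{align*}
e^{-w_k}\ex{BB^*}&=\ex{B\Psi,e^{-\beta(K-\mathcal E+\kappa|k|^2)}B\Psi}\\
&\ge\ex{B^*B}-\beta\ex{B\Psi,(K-\mathcal E+\kappa|k|^2)B\Psi}.
\end{align*}
By \eqref{e.R2} and \eqref{e.chi} the subtracted term is at most
\begin{equation}\label{e.err}
\frac C{n_0}\|b\Psi\|^2+\beta\|b\Psi\|\|b(f'_{jk})\Psi\|+\beta|\ex{WF\otimes\chi^2b\Psi,\Psi^{(1)}}|+C\beta n_0e^{-c\ell}.
\end{equation}
We have $\int\|b_X\Psi\|^2dX\le\ex{\cN+\cZ}\le C\sV$. So by \eqref{e.bessel} the first two terms sum to at most $C(1/n_0+k_0/J)\sV$.

For the third term we use Lemma~\ref{l.I}. By Lemmas~\ref{l.count} and~\ref{l.weight}, \eqref{e.apriori} and \eqref{e.KN}, for each $k$
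\[
\sum_j\|(\fe_\ell+\cW^{1/2})\chi^2b\Psi\|^2\le Cn_0\ell\,\sV,\qquad\sum_j\ex{\bX^{Z_j}+\cZ^{Z_j}}\le C\ell^6\sV/\beta .
\]
The number of low $k$ does not depend on $\beta$. The third term therefore sums to $O(\beta\cdot\beta^{-3/4}\cdot\beta^{-1/2}\ell^4\,\sV)=o(\sV)$.

Next, the canonical commutation and anticommutation relations give
\[
bb^*=1+\varsigma b^*b-d\Gamma_{\rm el}(FF^*)-\varsigma\,d\Gamma_{\rm nuc}(F^*F).
\]
Here $F(x,y)$ is read as an integral operator. Its norm is at most $\|f_{jk}\|_\infty\|\phi_\ell\|_1$. Commuting $\chi$ past $b$ changes it by $O(1/n_0)$. Hence
\[
\ex{BB^*}\le1+\varsigma\ex{B^*B}+Cn_0^{-1}\|b\Psi\|^2+Cn_0\sL^{-3}.
\]
Solving for $\ex{B^*B}$ proves the claim with $\ex{B^*B}$ in place of $\ex{\fn_{jk}\one_{n_j\le n_0}}$. By \eqref{e.transfer} we may replace it by $\|\chi\fb(f_{jk})\hat\Psi\|^2\ge\ex{\fn_{jk}\one_{n_j\le n_0}}$, with a total error $o(\sV)$.
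\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.T}]
We let $L,\beta,n_0,J,k_0\to\infty$ in this order. By \eqref{e.gamma}, \eqref{e.KN} and \eqref{e.bessel},
\begin{equation}\label{e.tight}
\sum_{j,k}(1+\beta|k|^2)\ex{\fn_{jk}}\le C\sV,\qquad\sum_j\ex{\one_{n_j>n_0}}\le C\sV/n_0 .
\end{equation}
There are $O(L^2)$ low modes whose cube meets the boundary. For $\varsigma=-1$ we have $\fn_{jk}\le1$. The density bound then follows from Lemma~\ref{l.occ} and \eqref{e.tight}, since $\sV^{-1}\sum'\bar n_k$ is a Riemann sum for the ideal density.

Let $\varsigma=+1$. Then $S(\Gamma^{\rm at})\le\sum H(\fn_{jk})$, with $H$ the Shannon entropy. A random variable $\fn\in\mathbb N_0$ satisfies
\[
H(\fn)\le s(\ex\fn),\qquad H(\fn)\le\eps(1+\ex\fn)+2\log(1/\eps)\ex{\one_{\fn\ne0}}\quad(0<\eps<1),
\]
where $s(x)=(1+x)\log(1+x)-x\log x$. The second bound is Gibbs' inequality with the weights $1$ for $\fn=0$ and $\eps^2e^{-\eps\fn}$ for $\fn\ge1$.

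The low boundary modes contribute $O(L^2\log L)$. For the other low modes we use
\[
H(\fn_{jk})\le H(\fn_{jk}\one_{n_j\le n_0})+H(\fn_{jk}\one_{n_j>n_0}).
\]
The second terms are negligible as $n_0\to\infty$, by \eqref{e.tight}. The function $s$ is increasing, concave and subadditive, and there are $O(k_0^3\sV)$ low modes. So by Lemma~\ref{l.occ} the first terms sum to at most $\sum's(\bar n_k)$, up to an error that is negligible as $J\to\infty$. This is a Riemann sum for the ideal entropy.

For the remaining modes use $s(x)\le wx-\log(1-e^{-w})$ with $w=\beta^{1/2}|k|$. By \eqref{e.tight} they contribute at most $C\sV/k_0$.
\end{proof}

\subsection{Momentum distribution}\label{s.mom}
\begin{proof}[Proof of \eqref{e.mom}]
Let $\Gamma$ be the canonical Gibbs state. By \eqref{e.main}, \eqref{e.gamma} and \eqref{e.S} it also satisfies \eqref{e.KN}. For any $\tau$, the potential $U-\delta\one_{|x|\le\tau}$ is strictly non-binding if $\delta$ is small. By \eqref{e.main} it gives the same free energy up to $o(\sV/\beta)$. The variational principle then shows that $\ex{\cP_\tau}=o(\sV/\beta)$.

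Now define $\cJ$ and $\gamma$ with a large fixed $R$. By \eqref{e.A} and \eqref{e.S},
\[
\beta\kappa\Tr(-\Delta)\gamma-S(\Gamma^{\rm at})\le\big(\ff_0(\varrho)+CR^{-2}+o(1)\big)\sV,\qquad\Tr\gamma=(\varrho+o(1))\sV .
\]
Let $\tilde m(k)$ be the expectation of $\gamma$ in the normalized plane wave of momentum $\beta^{-1/2}k$ on $\Lambda$. Averaging over the plane wave bases of $L^2(\Lambda)$ gives $S(\Gamma^{\rm at})\le(2\pi)^{-3}\sV\int s_\varsigma(\tilde m)$, where $s_\varsigma(x)=\varsigma(1+\varsigma x)\log(1+\varsigma x)-x\log x$. Hence $\tilde m$ minimizes
\[
\int\big[(\kappa|k|^2-\log z_\varrho)\tilde m-s_\varsigma(\tilde m)\big]dk
\]
up to $CR^{-2}+o(1)$. By strict convexity, $\tilde m$ is close to the ideal distribution in $L^1$ on compact subsets of $\R^3\setminus\{0\}$. Its second moment is bounded. The remaining mass $[\varrho-\varrho_c]_+$ therefore concentrates at the origin.

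It remains to compare with $m$. By Cauchy--Schwarz, replacing $\phi_\ell$ by $\phi$ changes $b_X\Psi$ in squared $L^2(dX)$-norm by at most
\[
Ce^{-c\ell}\sum_{i,k}\ex{\phi(x_i-y_k)}\le Ce^{-c\ell}\ex{\cN+\cD_\ell}.
\]
With \eqref{e.transfer} and Plancherel's theorem, $\|m(\beta^{-1/2}\cdot)-\tilde m\|_1=o(1)$. Let $R\to\infty$.
\end{proof}

\section{Zero temperature}\label{s.0}
Here we prove Proposition~\ref{p.0}, so $\varsigma=+1$. Lemma~\ref{l.count} with $\tau=L$ and \eqref{e.apriori} give
\begin{equation}\label{e.super}
\cN^2\le C\cN+CL^3(K+e^{-c\ell}\cN).
\end{equation}
As $\ell$ is arbitrary, $e(\rho)+E\rho\ge c\rho^2$. Comparison with Proposition~\ref{p.trial} shows that $a>0$.

\subsection{The basic inequality}
Let $\Psi\in\mathcal H_N$ be a real normalized ground state of $K-\mu\cN$, with $K\Psi=\mathcal E\Psi$ and $\rho=N/L^3$. Then $\mathcal E\le\mu N$, and
\begin{equation}\label{e.pos}
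K-\mathcal E+m\mu\ge0\quad\text{on }\mathcal H_{N-m}.
\end{equation}
We work along a sequence $\mu\to0$ on which $\rho/\mu$ tends to the upper limit in Proposition~\ref{p.0}. We let $L$ grow so fast that boundary terms are negligible, and pass to subsequences freely. Choose
\[
\ell=(\log\mu)^2,\qquad\sL=\mu^{-1/2},\qquad n_0=J\mu^{-1/2},\qquad t=\eps\sL,
\]
with $J$ large and $\eps\le\frac18$ a negative power of $2$. The limits are taken in the order $\mu\to0$, $\eps\to0$, $J\to\infty$. The symbol $\lesssim$ allows constants depending on $J$, $\eps$ and test functions, while $C$ does not depend on them. By \eqref{e.super}, $\rho\le C\mu$ and $\ex{\bK}\le C\mu^2L^3$.

Let $h\ge0$ be smooth and supported in the unit ball, with $\int h=1$, and let $h_\tau=\tau^{-3}h(\cdot/\tau)$. Put
\[
f=h_t(\cdot-Z),\qquad A=b(f),\qquad\bA=\fb(f),\qquad\Xi_m=\chi^2A^m\Psi\quad(m=1,2).
\]
Write $\fint=L^{-3}\int dZ$, where $Z\in\Lambda$ has distance at least $10\sL$ from the boundary. For vectors depending on $Z$ and possibly on a second point $X'$ we use the norm
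\[
\tn\Xi^2=\fint\int f(X')\|\Xi\|^2dX'
\]
and its inner product $(\cdot,\cdot)$. By Lemma~\ref{l.count} and \eqref{e.apriori}, for $\ell\le\tau\le\ell_1$,
\begin{equation}\label{e.av}
\fint\ex{\bX^Z}\le C\mu^{1/2},\quad\fint\ex{\cZ^Z}\le C\ell^6\mu^{1/2},\quad\fint\ex{\cD^Z}\le\ell^C\mu^{1/2},\quad\fint\ex{\fe_\tau^2}\le\frac C{\tau\mu^{1/2}}.
\end{equation}
By Lemma~\ref{l.weight}, $\|\Xi_m\|^2\lesssim\mu^m$, and the last two bounds hold in $\Xi_m$ with an extra factor $\lesssim\mu^m$. By the same lemma and \eqref{e.transfer},
\begin{equation}\label{e.tr2}
\tn{\cJ A\Psi-\bA\hat\Psi}\lesssim\ell^C\mu,\qquad\tn{\cJ\Xi_2-\chi^2\bA^2\hat\Psi}\lesssim\ell^C\mu^{3/2}.
\end{equation}

Let $\fn$ be the number of atoms centred in $B(Z,2t)$, and $\bT^Z$ the part of the form $\bT$ coming from this ball. Then $\bA^*\bA\le Ct^{-3}\fn$ and $\fint\ex{\bT^Z}\le Ct^3\mu^2$. Lemma~\ref{l.count} with $\tau=\sL$ gives $\fint t^{-3}\ex{\fn n}\le C\mu^{1/2}$. Thus
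\begin{equation}\label{e.dense}
\tn{\one_{n\ge n_0}A\Psi}^2\le C\mu/J+o(\mu).
\end{equation}
Also $\int\|\bA\hat\Psi\|^2dZ\ge N-\ex{\bK}-Ct^2\ex{\bT}$. By Lemma~\ref{l.count} only $O(L^{5/2})$ particles are expected near the boundary. Hence
\begin{equation}\label{e.m}
\bar\rho:=\tn{\chi A\Psi}^2\ge\rho-C(\eps^2+J^{-1})\mu-o(\mu).
\end{equation}

Now combine \eqref{e.pos} with \eqref{e.R2} for $G=F=f\phi_\ell$. The kinetic term is $\kappa\ex{\chi^2A\Psi,\Delta_ZA\Psi}$. Integrating by parts in $Z$, its average is at most $\kappa\tn{|\nabla_Z\chi|A\Psi}^2$. By \eqref{e.chi} and \eqref{e.dense} we obtain
\begin{equation}\label{e.basic}
I:=\fint\ex{WF\otimes\Xi_1,\Psi^{(1)}}\le\mu\bar\rho+C\mu^2/J+o(\mu^2).
\end{equation}
We shall show that
\begin{equation}\label{e.goal}
I\ge8\pi\kappa a\bar\rho^2-o_\eps(1)\mu^2,
\end{equation}
where $o_\eps(1)$ vanishes as first $\mu\to0$ and then $\eps\to0$. Proposition~\ref{p.0} follows from \eqref{e.m}, \eqref{e.basic} and \eqref{e.goal}.

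We need to know that high densities on the scale $t$ are negligible.

\begin{lemma}\label{l.ui}
For fixed $J$ and along a subsequence,
\[
\delta(J'):=\sup_\eps\limsup_{\mu\to0}\fint\Big\langle\frac{\fn^2}{\mu^2t^6}\one_{\fn>J'\mu t^3}\one_{n\le3n_0}\Big\rangle
\]
is finite for $J'=0$ and tends to zero as $J'\to\infty$.
\end{lemma}
\begin{proof}
Choose a configuration with law $|\Psi|^2$, and choose $Z$ uniformly in the union of the lattice cubes of side $\sL$ that meet $\Lambda$. Let $Q_i$ be the dyadic cube of side $2^{-i}\sL$ containing $Z$. Then
\[
\varrho_i=\frac{N_{Q_i}}{\mu|Q_i|}\one_{N_{Q_0}\le3n_0}
\]
is a martingale with $\varrho_i\le3\cdot8^iJ$. By Lemma~\ref{l.count} each second moment is at most $C+o(1)$. Along a subsequence the joint laws converge to those of an $L^2$-bounded martingale, whose squares are uniformly integrable. For $\eps=2^{-i}$, the variable $\fn\one_{n\le3n_0}/(\mu t^3)$ is at most the sum of a fixed number of translates of $\varrho_i$.
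\end{proof}

\subsection{The amplitude of two close atoms}
Let $\vartheta=\vartheta_{X'}=1-\eta(\dist(X',Y)/\ell_1)$. For $q\in\Omega=\{|u|,|r|,|r'|\le3\ell\}$ define the vectors
\[
\Upsilon(q)=\vartheta\,\Psi^{(2)}\big((X'+u,r),(X',r');\cdot\big),\qquad\mathbf j(u)=\vartheta\,\fb_{X'+u}\fb_{X'}\hat\Psi .
\]
Let $\Theta_0(q)$ and $\Theta_0'(q)$ be the functions $\Theta_\sM$ of the system with $N=2$, for $\sM=\{(1,1),(2,2)\}$ and for the exchanged matching.

\begin{lemma}\label{l.Ups}
For $\tau\ge1$,
\begin{gather}
\int_{\Omega\cap\{|q|\le\tau\}}\tn\Upsilon^2\le C\tau^6\mu^2,\label{e.U1}\\
\int_\Omega(1-\Theta_0^2-\Theta_0'^2)\tn\Upsilon^2+\int_\Omega\tn{\Theta_0\cJ\Upsilon-\mathbf j\,\phi_\ell\phi_\ell}^2+\int_{|u|\le3\ell}\tn{\nabla\mathbf j}^2\le C\mu^2.\label{e.U2}
\end{gather}
The bound \eqref{e.U1} also holds with $\vartheta$ replaced by $\one_{\dist(X',Y)\ge\ell_1/5}$. The spherical means of $\tn{\mathbf j}^2$ are at most $C\mu^2$. Moreover, for $\tau\ge0$,
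\begin{equation}\label{e.U3}
\tn{\textstyle\int_{\Omega\cap\{|u|\ge\tau\}}S_0\Upsilon}\le\big(C(1+\tau)^{-3/2}+o(1)\big)\mu .
\end{equation}
\end{lemma}
\begin{proof}
On the support of the cut-off the four particles are far from all others. So each particle belongs to a bounded number of such quadruples. The left side of \eqref{e.U1} is thus at most $CL^{-3}\ex{\cP_{3\tau}}$.

For the same reason the partition of unity factorizes, and $\vartheta\fa_\xi\fa_{\xi'}\hat\Psi=\Theta_0\cJ\Upsilon$. The three terms in \eqref{e.U2} are then bounded by $CL^{-3}$ times $\ex\bU$, $\ex\bX$ and $\ex\bT$, respectively. As $\mathbf j=0$ for $|u|\le R/2$, the bound on the spherical means follows as in \eqref{e.hardy}.

If $\Theta_0\ne1$, then $|u|\le C$ or $|r|+|r'|\ge c|u|$. There the local $L^2$-norm of $S_0$ decays exponentially in $|q|$. By \eqref{e.U1} we may therefore replace $\Upsilon$ by $\Theta_0\Upsilon$ in \eqref{e.U3}. Now use \eqref{e.U2} and the two properties of $S_0$ stated before Definition~\ref{d.a}.
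\end{proof}

Define $\Phi_\mu(q)=\mu^{-2}(\Xi_2,\Upsilon(q))$ and $j_\mu(u)=\mu^{-2}(\cJ\Xi_2,\mathbf j(u))$. Along a subsequence they converge weakly in $L^2_{\rm loc}$ to functions $\Phi$ and $j$.

Shifting $X'$ by a bounded amount changes $f(X')$ by $O(t^{-4})$ and $\vartheta$ by $O(1/\ell_1)$. By \eqref{e.U1} such changes do not affect the limit. A permutation of the four particles shifts $X'$ by $O(|q|)$, so $\Phi$ is antisymmetric in the electrons and in the nuclei.

For large $\ell$ the function $\Theta_0$ is locally independent of $\ell$. By \eqref{e.U2}, the functions $(1-\Theta_0^2-\Theta_0'^2)\Phi$, $\Theta_0\Phi-j\phi\phi$ and $\nabla j$ are square integrable. So is $(1-\Theta_0)j\phi\phi$. The function $j=\iint\phi\phi\,\Theta_0\Phi$ is even. We conclude that
\begin{equation}\label{e.struct}
\Phi-\cA(j\phi\phi)\in L^2(\R^9),\qquad\nabla j\in L^2(\R^3),\qquad\int_\Omega S_0\Phi_\mu\to\cL(\Phi).
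\end{equation}
The last statement uses \eqref{e.U1} and \eqref{e.U3}. Let $j_\infty$ be the constant with $j-j_\infty\in L^6$.

\begin{lemma}\label{l.1} We have $I=(\cL(\Phi)+o_\eps(1))\mu^2$.\end{lemma}
\begin{lemma}\label{l.2} We have $K_2\Phi=0$ in the sense of distributions.\end{lemma}
\begin{lemma}\label{l.3} We have $j_\infty\ge\bar\rho^2/\mu^2-o_\eps(1)$.\end{lemma}

By Lemma~\ref{l.2}, \eqref{e.struct} and Lemma~\ref{l.four} in the appendix, $\cL(\Phi)=8\pi\kappa aj_\infty$. So these three lemmas imply \eqref{e.goal}.

\subsection{Calculation of the interaction (proof of Lemma~\ref{l.1})}
By \eqref{e.far} and \eqref{e.av}, any region with $\dist(X,Y)\ge2\ell$ contributes
\[
\lesssim\mu^{3/2}\,(\mu^{1/2}/\ell)^{1/2}\,\mu^{1/4}=o(\mu^2).
\]
Next consider the region where $\dist(X,Y)<2\ell$ and $\cD^Z(Y)\ge1$. On the support of $\Xi_1$, \eqref{e.W} gives $\cW\le C\fe_{\ell_1}^2+C\ell_1n_0\cD^Z$ there. By \eqref{e.near} this region contributes
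\begin{equation}\label{e.l1}
\lesssim\mu^{3/2}\,(\mu^{1/2}/\ell_1)^{1/2}\,\ell^3\mu^{1/4}=o(\mu^2).
\end{equation}

If $\cD^Z(Y)=0$, then every particle in $B(Z,3\sL)$ belongs to a tight pair with $D_\alpha\ge4\ell_1$. It therefore suffices to keep the region where such a pair $\xi'$, necessarily unique, has $|X-X'|\le3\ell$. The particles other than $\xi'$ act on $\xi$ through $V^>_{\ell_1}$. Their field differs from that of all of $Y$ by at most $C\ell_1^{-2}$, on a set of $X$ of volume $Cn_0\ell^3$. So their contribution is again bounded by \eqref{e.l1}.

Summing over the labels of $\xi'$ we arrive at
\[
I=\fint\int dX'\int_\Omega dq\,f(X'+u)\phi_\ell(r)W_0(q)\big\langle\one_{|r'|\le\ell/20}(\one_{\cD^Z=0}\Xi_1)^{(1)}(\xi'),\Upsilon(q)\big\rangle+o(\mu^2).
\]
By \eqref{e.U1}, Cauchy--Schwarz bounds this by $\lesssim\ell^C\mu^2$. Relative errors that are a positive power of $\mu$ can thus be ignored. We make the following replacements.
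\begin{itemize}
\item $f(X'+u)$ becomes $f(X')$, with relative error $\ell/t$.
\item We apply $\cJ$ and \eqref{e.clean}, and replace $\one_{\cD^Z=0}\cJ\Xi_1$ by $\chi^2\bA\hat\Psi$. By \eqref{e.av} and \eqref{e.tr2} the relative error is $\ell^C\mu^{1/4}$. Here we use $\int f\|\fa_{\xi'}\Xi\|^2d\xi'\lesssim\mu\|\Xi\|^2$ for $\Xi$ supported in $n\le2n_0$.
\item $\fa_{\xi'}$ becomes $\phi_\ell(r')\fb_{X'}$. Since $\bX^Z$ commutes with $\chi$ and $\bA$, the relative error is $\mu^{1/2}$.
\item $\chi^2$ is commuted to the left, with relative error $1/n_0$, and $\phi_\ell$ becomes $\phi$.
\end{itemize}
The result is
\[
I=\Big(\chi^2\fb_{X'}\bA\hat\Psi,\ \cJ\int_\Omega S_0\Upsilon\Big)+o(\mu^2).
\]
By \eqref{e.U3} the second vector has norm at most $C\mu$.

It remains to replace $\fb_{X'}$ by $\bA$. The operator $\int f(X')(\fb_{X'}-\bA)^*(\fb_{X'}-\bA)dX'$ is bounded by $Ct^{-3}\fn$. By Poincar\'e's inequality it is also bounded by $Ct^{-1}\bT^Z$. Inserting it between $\bA^*$ and $\bA$ costs a factor $Ct^{-3}\fn$. We use the second bound where $\fn\le J'\mu t^3$ and the first elsewhere. This gives
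\[
\tn{\chi^2(\fb_{X'}-\bA)\bA\hat\Psi}^2\le C\big(J'\eps^2+\delta(J')+o(1)\big)\mu^2 .
\]
Choose $J'=1/\eps$ and use \eqref{e.tr2} and \eqref{e.struct}. \qed

\subsection{The scattering equation (proof of Lemma~\ref{l.2})}
Let $\omega\in C_c^\infty(\R^9)$ be real. Let $G$ be the function of four particles given by $h(X''-X')\omega(q)$, where $X''$ is the centre of the second pair and $X'$ is a parameter. Then $\int K_2G\,dX'=K_2\omega$. Since bounded shifts in $f$ and $\vartheta$ are negligible,
\[
\mu^2\int\Phi_\mu K_2\omega=\big(\vartheta\Xi_2,\sa(K_2G)\Psi\big)+o(\mu^2).
\]
Put $\vartheta'=1-\eta(4\dist(X',Y)/\ell_1)$, which equals $1$ near the support of $\vartheta$. Let $\Upsilon'=\vartheta'\sa(G)\Psi$ and $K'=K-\mathcal E+2\mu\ge0$. By \eqref{e.U1}, $\tn{\Upsilon'}\lesssim\mu$. By \eqref{e.R1} we have to show that the interaction term with $\Xi=\vartheta\Xi_2$ and the form $(\vartheta\Xi_2,K'\Upsilon')$ are both $o(\mu^2)$.

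\emph{The interaction term.} The four particles are neutral in total. On the support of $\vartheta'$ they interact with $Y$ through $V^>_\tau$, with $\tau=\ell_1/8$. Let $\fe'$ be the $L^2$-norm of $\nabla V_\tau^>*\nu$ on a large fixed ball around $X'$. For $\Xi$ supported in the support of $\vartheta'$, \eqref{e.U1} gives
\begin{equation}\label{e.Wq}
\fint\int f(X')\,|\ex{WG\otimes\Xi,\Psi^{(2)}}|\,dX'\lesssim\mu\,\tn{\fe'\Xi}.
\end{equation}
We have $\tn{\fe'\Xi_2}^2\lesssim t^{-3}\tn{\fe_\tau\Xi_2}^2\lesssim\mu^3$. So the interaction term is $\lesssim\mu^{5/2}$.

\emph{The energy of $\Upsilon'$.} Adding the four particles back changes $\fe'$ by $O(1)$, and the number of isolated quadruples near $X'$ is bounded. Hence $\tn{\fe'\Upsilon'}^2\lesssim L^{-3}\ex{\cF_\tau}+\mu^2\lesssim\mu/\ell_1$. In \eqref{e.R2} with the cut-off $\vartheta'$, the first two terms are $\lesssim\mu^2$ by \eqref{e.U1}. With \eqref{e.Wq},
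\[
(\Upsilon',K'\Upsilon')\lesssim\mu^{3/2}\ell_1^{-1/2}.
\]

\emph{The energy of $\vartheta\Xi_2$.} Use \eqref{e.R2} with $F\otimes F$ and the cut-off $\vartheta\chi^2$. On $n\le2n_0$ we have $\int f|\nabla\vartheta|^2dX'\lesssim\mu\ell_1$. So the gradient term, the term $2\mu$, and the terms with $K_1F$ are $\lesssim\ell_1\mu^3$.

We bound all interaction terms, including $W_0$, by Cauchy--Schwarz. By \eqref{e.W} with $\tau=\ell$, the vector $(W_0+W)F\otimes F\otimes\Xi_2$ has averaged norm $\lesssim t^{-9/2}(\ell n_0)^{1/2}\mu$. On its support, the squared norm of $\Psi^{(2)}$ is at most
\[
\ex{(n+\cZ^Z)^2\one_{n\le3n_0}}\le Cn_0^2(1+\ex{\cZ^Z}),
\]
because $\cZ^Z\le n^2$. Thus
\[
(\vartheta\Xi_2,K'\vartheta\Xi_2)\lesssim t^{-9/2}\ell^{1/2}n_0^{3/2}\mu\lesssim\ell^{1/2}\mu^{5/2}.
\]

As $K'\ge0$, we conclude that $|(\vartheta\Xi_2,K'\Upsilon')|\lesssim\mu^2(\ell/\ell_1)^{1/4}=o(\mu^2)$. \qed

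\subsection{The value at infinity (proof of Lemma~\ref{l.3})}
We have $j_\infty=\lim_{\tau\to\infty}\lim_{\mu\to0}\int h_\tau j_\mu$, and $\tn{\int h_\tau\mathbf j}\le C\mu$ by Lemma~\ref{l.Ups}. Let $J'=1/\eps$ and
\[
\Xi=\one_{\fn\le J'\mu t^3}\chi^2\bA^2\hat\Psi .
\]
By Lemma~\ref{l.ui} and \eqref{e.tr2}, $\tn{\Xi-\cJ\Xi_2}=o_\eps(1)\mu$, and $\tn\Xi^2\le C(\delta(0)+o(1))\mu^2$. So we may replace $\cJ\Xi_2$ by $\Xi$ in $j_\mu$.

For fixed $\tau$ we may also drop $\vartheta$. Indeed $\tn{(1-\vartheta)\Xi}^2\lesssim\ell_1^3\mu^3$, while the density of couples of atoms within distance $\tau$ is at most $C\tau^6\mu^2$.

Next we replace $h_\tau(X-X')$ by $f(X)$. Dilating $h_\tau$ to $h_t$ and then translating it from $X'$ to $Z$ shows that
\[
h_\tau(X-X')-f(X)=\operatorname{div}_X\mathbf w(X,X'),\qquad|\mathbf w|\le C(\tau+|X-X'|)^{-2}\one_{|X-Z|\le2t}.
\]
The kernel $\mathbf k(X,X')=f(X')\mathbf w(X,X')$ has squared Hilbert--Schmidt norm at most $Ct^{-3}/\tau$ and operator norm at most $Ct^{-2}$. The canonical commutation relations give
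\[
\int\|\fb(\mathbf k(X,\cdot))^*\Xi\|^2dX\le Ct^{-3}(\tau^{-1}+J'\eps^2)\|\Xi\|^2 .
\]
Integrate by parts in $X$ and use $\fint\ex{\bT^Z}\le Ct^3\mu^2$. The error of the replacement is then at most $C(\tau^{-1}+\eps)^{1/2}\mu\tn\Xi$. It follows that
\[
j_\infty=\mu^{-2}(\Xi,\bA^2\hat\Psi)+o_\eps(1)=\mu^{-2}\tn{\chi\bA^2\hat\Psi}^2+o_\eps(1).
\]

Finally let $\chi_-=\eta((n-2)/n_0)$, which commutes with $\bA^*\bA$. Then $\|\chi\bA\hat\Psi\|^2=\ex{\chi_-^2\bA^*\bA}$, and
\[
\|\chi\bA^2\hat\Psi\|^2\ge\ex{\chi_-^2\bA^*\bA(\bA^*\bA-\|f\|^2)}\ge\|\chi\bA\hat\Psi\|^4-Ct^{-3}\|\chi\bA\hat\Psi\|^2 .
\]
Average over $Z$ and use Jensen's inequality, \eqref{e.tr2} and $t^{-3}=o(\mu)$. \qed

\section{Trial states}\label{s.trial}
In this section we prove Proposition~\ref{p.trial}. It does not depend on the previous sections.

\subsection{The ideal gas}
Let $G(X_1,\dots,X_N)$ have statistics $\varsigma$ and be supported where the centres are at least $\ell$ from each other and from the boundary. Map it to the antisymmetrization in the electrons of $G\prod_\alpha\phi_\ell(r_\alpha)$. The $N!$ terms have disjoint supports, so after normalization this is an isometry into $\mathcal H_N$. By Newton's theorem the expectation of $K$ is $\kappa\|\nabla G\|^2+O(Ne^{-c\ell})$.

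Take $\ell=(\log\beta)^2$. Fill $\Lambda$ with cubes of side $J\beta^{1/2}$ and distribute the atoms among them as evenly as possible. In each cube take the canonical Gibbs state of the ideal gas, truncated to finitely many eigenfunctions. Approximate these in $H^1$ by orthonormal functions that vanish near the boundary and near the sets $X_\alpha=X_\beta$. This is possible since those sets have codimension $3$.

By scaling, the approximations can be chosen independently of $\beta$. The support condition then holds for large $\beta$. The product state gives the upper bound on $\ff$ when the approximations are removed and $J\to\infty$. Using ground states in cubes of side $J\rho^{-1/3}$ gives the bound on $e$ for $\varsigma=-1$.

\subsection{The scattering length}
Let $\varsigma=+1$ and $\ell=(\log\rho)^2$. Fix $\omega$ as in Definition~\ref{d.a} and call the value of the bracket there $\mathfrak g$. Let $f$ be a fixed real normalized function in $C_c^\infty$ of a ball, dilated by $\rho^{-1/2}$. Let $F=f\phi_\ell$ and let $n$ be of order $\rho^{-1/2}$. We construct an $n$-atom state in the ball with
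\begin{equation}\label{e.ball}
\ex K=n\kappa\|\nabla f\|^2+\tfrac12n^2\mathfrak g\|f\|_4^4+o(\rho^{1/2}).
\end{equation}

Put $\omega_f=f(\frac{X+X'}2)^2\omega$ and
\[
G=\eta\Big(\sum_{\alpha<\beta}\eta\Big(\frac{|X_\alpha-X_\beta|}{2\ell}\Big)\Big)\Big[\prod_\alpha F(\xi_\alpha)-\frac12\sum_{\alpha<\beta}\omega_f(\xi_\alpha,\xi_\beta)\prod_{\alpha'\ne\alpha,\beta}F(\xi_{\alpha'})\Big].
\]
Let $\Psi$ be the signed sum of $G$ over all permutations of the electrons. It is also antisymmetric in the nuclei, and its energy is $\ex{\Psi,KG}/\ex{\Psi,G}$. On the support of $G$ all $n$ pairs are tight, and at most one couple of centres is within $2\ell$. So only the identity and at most one transposition contribute to $\Psi$ there.

We split the integrals according to the number $m$ of centres having another centre within $6\ell$. Each of the other $n-m$ atoms enters both $\Psi$ and $G$ through a factor $F$. All its interactions therefore integrate to zero by Newton's theorem.

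After integration over their internal variables, the $m$ remaining atoms give a factor at most $C(m\ell)^C\|f\|_\infty^{2m}$. Their centres form at most $m/2$ connected groups. Summing over spanning forests, and using $n\|f\|_\infty^2=O(\rho)$, the region with a given $m\ge2$ contributes at most $(m\ell)^C\,O(\ell^3\rho^{1/2})^{\lceil m/2\rceil}$. Hence $\ex{\Psi,G}=1+o(1)$, and the regions $m\ge3$ contribute $O(\ell^C\rho)$ to the energy.

The region $m=0$ gives the first term of \eqref{e.ball}. In the region $m=2$ the cut-off equals $1$. Up to $o(\rho^{1/2})$ this region gives
\[
\binom n2\int_{|u|\le6\ell}\big(\cA(F\otimes F)-\omega_f\big)K_2\big(F\otimes F-\tfrac12\omega_f\big)=\binom n2\|f\|_4^4\,(\mathfrak g+o(1)).
\]
Here we used that $f$ varies on the scale $\rho^{-1/2}$, that $K_2(\phi\phi)=S_0$, and that $\ex{\Phi_0,K_2\omega}=2\cL(\omega)$. This proves \eqref{e.ball}.

As in \cite{LL}, fill all but a small fraction of the unit cube with finitely many disjoint balls. Dilate by $J\rho^{-1/2}$ and repeat periodically. Distribute the atoms in proportion to the volumes, and average the state in each ball over rotations. By Newton's theorem different balls do not interact. We can choose $\|f\|_4^4$ arbitrarily close to the inverse volume of the ball. The first term of \eqref{e.ball} then contributes $O(\rho^2/J^2)$ to the energy density. Letting $J\to\infty$ and then removing the two approximations gives
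\[
\limsup_{\rho\to0}\rho^{-2}(e(\rho)+E\rho)\le\mathfrak g/2 .
\]
Take the infimum over $\omega$. \qed

\appendix
\section{The four-body problem}\label{s.app}
\begin{lemma}\label{l.four}
Let the system be strictly non-binding and $\varsigma=+1$. Let $\Phi$ be a real distributional solution of $K_2\Phi=0$, antisymmetric in the electrons and in the nuclei. Suppose that $\Phi-\cA(j\phi\phi)\in L^2$, where $j$ is even, $\nabla j\in L^2$ and $j-j_\infty\in L^6$. Then $\cL(\Phi)=8\pi\kappa aj_\infty$.
\end{lemma}
\begin{proof}
Mollifying $j$ changes it by an $L^2$-function. We may thus assume that $j_0=j_\infty-j$ is bounded and $\Delta j_0\in L^2$. Write
\[
\omega_*=j_\infty\Phi_0-\Phi=\cA(j_0\phi\phi)+\Phi',\qquad\Phi'\in L^2 .
\]
Then $K_2\omega_*=j_\infty\cA S_0$. Also $K_2(j_0\phi\phi)=-2\kappa(\Delta j_0)\phi\phi+j_0S_0\in L^2$. Hence $K_2\Phi'\in L^2$, and so $\Phi'\in H^2$.

Define $\omega_\tau\in H^2$ by replacing $j_0$ with $j_\tau=j_0\,\eta(|u|/\tau)$. As $\tau\to\infty$,
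\[
K_2\omega_\tau\to K_2\omega_*\text{ in }L^2,\qquad\cL(\omega_\tau)\to\cL(\omega_*),\qquad\ex{\omega_\tau,K_2(\omega_*-\omega_\tau)}\to0 .
\]
This follows from three facts: $\nabla j_\tau\to\nabla j_0$ and $\Delta j_\tau\to\Delta j_0$ in $L^2$, the function $\iint S_0\phi\phi$ decays exponentially in $u$, and all exchange terms decay exponentially in $q$. In particular $\ex{\omega_\tau,K_2\omega_\tau}\to2j_\infty\cL(\omega_*)$.

Since $K_2\ge0$, the functional $\mathcal G(\omega)=\frac12\ex{\omega,K_2\omega}-2j_\infty\cL(\omega)$ on antisymmetric functions is convex. So for fixed $\omega\in H^2$,
\[
\mathcal G(\omega)-\mathcal G(\omega_\tau)\ge\ex{\omega-\omega_\tau,K_2(\omega_\tau-\omega_*)}\to0 .
\]
Thus $\inf\mathcal G=\lim\mathcal G(\omega_\tau)=-j_\infty\cL(\omega_*)$. If $j_\infty\ne0$, scaling and Definition~\ref{d.a} give $\inf\mathcal G=j_\infty^2(8\pi\kappa a-\cL(\Phi_0))$, and the claim follows.

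If $j_\infty=0$, we use that $a$ is finite, as shown after \eqref{e.super}. This implies $\cL(\omega)^2\le C\ex{\omega,K_2\omega}$. Hence $\cL(\Phi)=-\lim\cL(\omega_\tau)=0$.
\end{proof}

\end{document}
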